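\documentclass[11pt,leqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\E{{\mathcal E}}
\def\LL{{\mathcal L}}
\def\NA{{\rm NA}}

\title[Finite rank operators and property B]{A Bishop-Phelps-Bollob\'as theorem for finite rank operators and Lindenstrauss' property B}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study norm attaining operators of finite rank on arbitrary real Banach spaces. We prove a Bishop-Phelps-Bollob\'as theorem for operators into $\ell_2^n$ that holds for every domain, after the directions orthogonal to the almost attained value are shrunk by a fixed factor. It implies that every infinite-dimensional real Banach space admits norm attaining operators onto every finite-dimensional space. We also show that a finite-dimensional space has Lindenstrauss' property B whenever the curvature of its unit sphere vanishes almost everywhere. Hence, in every dimension, most norms in the sense of Baire category have property B, and among them there are smooth and strictly convex norms.
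\end{abstract}

\maketitle

\section{Introduction}

By the Bishop-Phelps Theorem \cite{BP}, every continuous linear functional on a Banach space is a limit of functionals that attain their norm. Bollob\'as \cite{Bol} observed that a point where the norm is almost attained can be approximated at the same time. This paper is about what remains of these facts when one functional is replaced by finitely many.

All spaces will be real. We write $B_X$, $S_X$ and $X^*$ for the closed unit ball, the unit sphere and the dual of a Banach space $X$. The space of bounded operators from $X$ into $Y$ is $\LL(X,Y)$, and $\NA(X,Y)$ is the set of those that attain their norm. Euclidean norms are denoted by $|\cdot|$.

The following notion goes back to Lindenstrauss \cite{Lin}.

\begin{definition}
A Banach space $Y$ has \emph{property B} if $\NA(X,Y)$ is dense in $\LL(X,Y)$ for every Banach space $X$.
\end{definition}

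The classical sufficient conditions are property $\beta$ \cite{Lin}, which in finite dimensions means that the unit ball is a polytope, and the weaker property quasi-$\beta$ \cite{AAP}. Both produce faces of codimension one in the unit sphere, so they exclude strictly convex spaces of dimension greater than one. No infinite-dimensional strictly convex space has property B \cite{Go,Ac}, and there are compact operators that cannot be approximated by norm attaining ones \cite{Ma}. Johnson and Wolfe \cite{JW} asked whether finite-dimensional spaces have property B. This question is recalled by Acosta, Masty{\l}o and Soleimani-Mourchehkhorti \cite{AMS}, and it is listed as open in \cite{KLMR}.

The known positive results for Euclidean ranges put hypotheses on the domain. This is the case for denseness, which holds under the Radon-Nikod\'ym property \cite{Bou}. It is also the case for the Bishop-Phelps-Bollob\'as property introduced in \cite{AAGM}, see for instance \cite[Proposition 2.3]{AMS}.

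For an arbitrary domain even existence is a problem. Kadets, L\'opez, Mart\'in and Werner \cite{KLMW} asked whether every Banach space of dimension at least two admits a norm attaining operator of rank two into a Hilbert space. They showed that this amounts to finding a norm attaining $f\in S_{X^*}$ with a \emph{mate}, that is, a nonzero $g\in X^*$ such that $f^2+g^2\le1$ on $B_X$. One cannot rely on subspaces of norm attaining functionals, since there may be none of dimension two \cite{Rm}.

We obtain two results that hold for every domain. The first one is a Bishop-Phelps-Bollob\'as theorem for operators into $\ell_2^n$, in which the directions orthogonal to the almost attained value are multiplied by a factor $\theta>0$ (Theorem \ref{th-BPB}). This factor depends neither on the domain nor on the accuracy required for the operator. As a consequence, every operator into an $n$-dimensional space can be approximated by norm attaining operators after composing it with an automorphism of the range, whose condition number is bounded in terms of $n$. In particular norm attaining operators of every finite rank exist (Corollary \ref{cor-rank}).

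The second result gives exact denseness. It uses the following notion.

\begin{definition}
Let $Y=(\R^n,\|\cdot\|)$. A point $y\in S_Y$ is \emph{flat} if there is $y^*\in S_{Y^*}$ with $y^*(y)=1$ and
$$
\|y+u\|=1+y^*(u)+o(|u|^2)\qquad\text{as }u\to0.
$$
\end{definition}

We prove that $Y$ has property B if almost every point of $S_Y$ is flat (Theorem \ref{th-B}). So the question of Johnson and Wolfe has a positive answer for a residual set of norms in every dimension, and property B is compatible with smoothness and strict convexity in every finite dimension (Corollary \ref{cor-generic}).

The main step is the construction of a $C^1$ map from a torus into $X^*$, almost all of whose values attain their norm. Its partial derivatives at a suitable point are, up to a factor, mates of its value there. The estimate that proves this is a form of Glaeser's inequality for nonnegative functions. In Lemma \ref{le-slide} we slide one convex body inside another, as in the Aleksandrov-Bakelman-Pucci method. The category argument in Corollary \ref{cor-generic} is a version for norms of a theorem of Zamfirescu \cite{Za}.

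We will use the following facts from convexity (see \cite[Sections 6.3 and 6.4]{EG} and \cite[Sections 4.2 and 5.1]{Sch}). For a convex body $V\subset\R^n$ and a Borel set $\omega$ of unit vectors, let $\mu_V(\omega)$ be the area of the set of boundary points of $V$ having an outer normal in $\omega$. The support function of a compact convex set $K$ is denoted by $h_K$.

\begin{proposition}\label{pr-convex}
{\rm(a)} A convex function $\varphi$ on $\R^n$ has a second order Taylor expansion at almost every point. The trace of its Hessian is the density of the absolutely continuous part of the positive measure $\Delta\varphi$.

{\rm(b)} $\mu_V$ is a finite Borel measure, and $\mu_{V+K}\ge\mu_V$ for every nonempty compact convex set $K$.
\end{proposition}

The inequality in (b) holds because $\mu_{V+K}-\mu_V$ is a sum of mixed area measures, which are nonnegative.

\section{The main results}

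We fix $d\ge1$. The letter $c$ denotes positive constants that depend only on $d$ and may change from line to line. Let $\T=\R^d/(2\pi\mathbb Z)^d$ with its invariant probability measure. Integrals with no indicated domain are taken over $\T$.

Let $H_t$ be convolution with the heat kernel $p_t(\xi)=(4\pi t)^{-d/2}e^{-|\xi|^2/4t}$. For every integer $k\ge0$ we put
$$
P_k=2^k\int_0^\infty e^{-2^kt}H_t\,dt=2^k(2^k-\Delta)^{-1}\qquad\text{and}\qquad Q_k=H_{2^{-k}}.
$$
So $P_k$ is convolution with a radially decreasing probability density $q_k$ on $\R^d$. These operators will act only on functions with values in finite-dimensional spaces. If $u$ is a differentiable $X^*$-valued function, we regard $\nabla u(\xi)$ as an operator from $X$ into $\ell_2^d$.

We need some standard properties of these operators.

\begin{lemma}\label{le-P}
Let $0\le k\le m$ and let $u,v$ be bounded measurable functions on $\T$.
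\begin{enumerate}
\item[(i)] $\|\nabla P_ku\|_\infty\le c2^{k/2}\|u\|_\infty$ and $\|\nabla(Q_m-I)P_k^2u\|_\infty\le c2^{3k/2-m}\|u\|_\infty$.
\item[(ii)] $P_{k+1}\bigl(\frac{u+v}2\bigr)-P_ku=\frac12P_{k+1}(v-P_ku)$, and
$$
2^k(P_ku-P_mv)=P_k\bigl(2^ku-2^mv+(2^m-2^k)P_mv\bigr).
$$
\item[(iii)] If $u$ is $X^*$-valued and $v$ is $X$-valued, then $[u,v]_m:=\langle P_mu,v\rangle-\langle u,P_mv\rangle$ has integral zero and
$$
\bigl|P_k[u,v]_m\bigr|\le c2^{(k-m)/2}\|u\|_\infty\|v\|_\infty.
$$
\item[(iv)] If $u\ge0$, then $|\nabla Q_kP_ku|\le c2^{k/2}P_ku$ at every point.
\item[(v)] If $\psi\ge0$ is integrable and $t>0$, the set $\{\sup_kP_k\psi>t\}$ has measure at most $ct^{-1}\int\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating the corresponding bounds for $p_t$ gives
$$
\int_{\R^d}|\nabla q_k|\le c2^{k/2}\qquad\text{and}\qquad\int_{\R^d}|\zeta|\,q_k(\zeta)\,d\zeta\le c2^{-k/2}.
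$$
This proves the first estimate in (i). The second one follows from it, because $(Q_m-I)P_k=2^k\int_0^{2^{-m}}H_t(P_k-I)\,dt$ has norm at most $2^{k+1-m}$ on $L_\infty$. The identities in (ii) are checked by applying $2^{k+1}-\Delta$ and $2^k-\Delta$, respectively.

The first assertion in (iii) is the symmetry of $P_m$. For the second one, note that $P_k[u,v]_m(\xi)$ equals
$$
\int_{\R^d}\int_{\R^d}q_m(\zeta)\bigl(q_k(\xi-\eta)-q_k(\xi-\eta+\zeta)\bigr)\langle u(\eta-\zeta),v(\eta)\rangle\,d\eta\,d\zeta,
$$
and use the two bounds above.

For (iv) we use that $|\nabla p_t|\le ct^{-1/2}p_{2t}$, and that $H_sP_ku\le e^{2^ks}P_ku$ when $u\ge0$. Finally, $\sup_kP_k\psi$ is dominated by the Hardy-Littlewood maximal function of $\psi$ \cite[Chapter III, Section 2]{St}, which gives (v).
\end{proof}

The next lemma plays the role of the variational step in the Bishop-Phelps Theorem. It is essential that the perturbation of $g$ is smooth. In exchange, only a smoothed displacement is controlled.

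\begin{lemma}\label{le-minimax}
Let $g:\T\to X^*$ and $x:\T\to B_X$ be continuous functions with values in finite-dimensional subspaces. Let $P=P_m$ for some $m$, and let $\kappa,\tau>0$. Then there are simple functions $j:\T\to B_{X^*}$ and $y:\T\to B_X$ such that $\phi=g-\kappa Pj$ and $w=P(y-x)$ satisfy
$$
\int\bigl(\|\phi\|-\langle\phi,y\rangle\bigr)\le\tau\qquad\text{and}\qquad\int\bigl(\|w\|-\langle j,w\rangle\bigr)\le\tau.
$$
\end{lemma}

\begin{proof}
As $y$ ranges over the simple $B_X$-valued functions, the functions $P(y-x)$ are uniformly Lipschitz. So there is a finite measurable partition of $\T$ on whose pieces each of them oscillates by at most $\tau/2$. Let $J$ be the weak-star compact convex set of $B_{X^*}$-valued functions that are constant on these pieces. Then
\begin{equation}\label{eq-J}
\max_{j\in J}\int\langle j,P(y-x)\rangle\ge\int\|P(y-x)\|-\frac\tau2\qquad\text{for every }y.
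\end{equation}
The function
$$
\Phi(y,j)=\int\langle g,y\rangle-\kappa\int\langle j,P(y-x)\rangle=\int\langle g-\kappa Pj,y\rangle+\kappa\int\langle j,Px\rangle
$$
is affine in each variable and weak-star continuous in $j$. By the minimax theorem \cite{Fan}, $\min_j\sup_y\Phi=\sup_y\min_j\Phi$. Hence, for $\tau'=\min\{\tau,\kappa\tau/2\}$, there are $j$ and $y$ such that
$$
\sup_{y'}\Phi(y',j)-\tau'\le\Phi(y,j)\le\min_{j'}\Phi(y,j')+\tau'.
$$
Since $\phi$ is continuous, $\sup_{y'}\int\langle\phi,y'\rangle=\int\|\phi\|$. So the left inequality gives the first assertion. The right one and \eqref{eq-J} give the second.
\end{proof}

The following proposition is the core of the paper.

\begin{proposition}\label{pr-main}
Let $X$ be a Banach space, and let $f\in X^*$ and $G\in\LL(X,\ell_2^d)$ satisfy $f(z)^2+|Gz|^2\le1$ for every $z\in B_X$. Assume that $0<r<1$, $\beta\ge r^2$, $x_0\in B_X$ and $f(x_0)\ge1-r^2$. Then there are $x\in B_X$, $g\in X^*$ and $G'\in\LL(X,\ell_2^d)$ such that
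\begin{enumerate}
\item[(a)] $g(x)=\|g\|$ and $\|x-x_0\|\le cr^2/\beta$,
\item[(b)] $\|g-f\|\le c(r+\beta)$, $\|G'-G\|\le c\beta/r$ and $|Gx|^2\le c\beta$,
\item[(c)] $|G'(z-x)|^2\le c\beta r^{-2}g(x-z)$ for every $z\in B_X$.
\end{enumerate}
\end{proposition}

\begin{proof}
We divide the proof into four steps.

\medskip
\emph{Step 1. The construction.} Let $G_1,\dots,G_d$ be the coordinates of $G$. We define functions $a_k:\T\to X^*$, $b_k:\T\to B_X$ and $\sigma_k:\T\to\R$ by induction, and we write
$$
g_k=P_ka_k,\qquad x_k=P_kb_k,\qquad s_k=P_k\sigma_k.
$$
We start with
$$
a_0(\xi)=f+2r\sum_{i=1}^d\sin\xi_i\,G_i,\qquad b_0(\xi)=x_0,\qquad\sigma_0(\xi)=\|a_0(\xi)\|.
$$
Thus $g_0(\xi)=f+r\sum_i\sin\xi_i\,G_i$, and $P_0b_0$ is the constant $x_0$.

Once $a_k,b_k,\sigma_k$ are defined, we apply Lemma \ref{le-minimax} to $g_k$, $x_k$, $P_{k+1}$ and $\kappa=2^{-k}\beta$. We obtain $j_k$, $y_k$ and $\phi_k=g_k-2^{-k}\beta P_{k+1}j_k$, and we put
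$$
a_{k+1}=\frac{a_k+\phi_k}2,\qquad b_{k+1}=\frac{b_k+y_k}2,\qquad\sigma_{k+1}=\frac{\sigma_k+\|\phi_k\|}2.
$$
By Lemma \ref{le-P}(ii),
\begin{equation}\label{eq-incr}
g_{k+1}-g_k=-2^{-k-1}\beta P_{k+1}^2j_k,\qquad w_k:=x_{k+1}-x_k=\tfrac12P_{k+1}(y_k-x_k).
\end{equation}
Write $\delta_k=\|\phi_k\|-\langle\phi_k,y_k\rangle\ge0$. We take $\tau$ in Lemma \ref{le-minimax} so small that
\begin{equation}\label{eq-error}
2^k\int\delta_k+2\beta\int\bigl(\|w_k\|-\langle j_k,w_k\rangle\bigr)\le2^{-k-1}r^2.
\end{equation}

For every $z\in B_X$ we have
\begin{equation}\label{eq-pos}
2^k\bigl(\sigma_k-\langle a_k,z\rangle\bigr)=\|a_0\|-\langle a_0,z\rangle+\sum_{m<k}2^m\bigl(\|\phi_m\|-\langle\phi_m,z\rangle\bigr),
\end{equation}
and each of the differences on the right is nonnegative. In particular $\sigma_k\ge\|a_k\|$, and so $s_k\ge\|g_k\|$.

By \eqref{eq-incr} and Lemma \ref{le-P}(i), $(g_k)$ converges in $C^1(\T,X^*)$ to a function $g_\infty$, and
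\begin{equation}\label{eq-conv}
\|g_N-g_k\|_\infty\le2^{-k}\beta,\qquad\|\nabla g_N-\nabla g_k\|_\infty\le c2^{-k/2}\beta\qquad(k\le N\le\infty).
\end{equation}
The sequence $(\phi_k)$ also converges uniformly to $g_\infty$.

\medskip
\emph{Step 2. Convergence of the points.} Consider the functions
$$
\E_k=2^k\bigl(\sigma_k-\langle g_k,b_k\rangle\bigr)\qquad\text{and}\qquad\nu_k=2^k\bigl(s_k-\langle g_k,b_k\rangle\bigr).
$$
They have the same integral, and $\nu_k\ge2^k(s_k-\|g_k\|)\ge0$. Since $\|a_0\|\le(1+4dr^2)^{1/2}$ and $\int\langle g_0,x_0\rangle=f(x_0)$, we have $\int\E_0\le(2d+1)r^2$.

Put $h=\phi_k-g_k=-2^{-k}\beta P_{k+1}j_k$, so that $g_{k+1}=\phi_k-h+\frac12P_{k+1}h$. Then
\begin{align*}
\E_{k+1}-\E_k&=2^k\bigl(\|\phi_k\|-\langle g_{k+1},y_k\rangle-\langle g_{k+1}-g_k,b_k\rangle\bigr)\\
&=2^k\bigl(\delta_k+\langle h,y_k\rangle-\langle P_{k+1}h,b_{k+1}\rangle\bigr)\\
&=2^k\bigl(\delta_k+\langle h,y_k-x_k\rangle-\langle h,w_k\rangle-[h,b_{k+1}]_{k+1}\bigr).
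\end{align*}
In view of \eqref{eq-incr}, this can be written as
\begin{equation}\label{eq-energy}
\E_{k+1}-\E_k=2^k\delta_k-2\beta\langle j_k,w_k\rangle+\beta\langle P_{k+1}j_k,w_k\rangle+R_k,
\end{equation}
where $R_k=\beta[P_{k+1}j_k,b_{k+1}]_{k+1}-\beta[j_k,y_k-x_k]_{k+1}$. By Lemma \ref{le-P}(iii),
\begin{equation}\label{eq-R}
\int R_k=0\qquad\text{and}\qquad\sum_{m\ge k}|P_kR_m|\le c\beta.
\end{equation}
Integrating \eqref{eq-energy} and using \eqref{eq-error}, we obtain
$$
\int\E_{k+1}+\beta\int\|w_k\|\le\int\E_k+2^{-k-1}r^2.
$$
Recall that $\int\E_k=\int\nu_k\ge0$. Hence, if $\rho=\sum_k\|w_k\|$, then
\begin{equation}\label{eq-mass}
\beta\int\rho\le cr^2\qquad\text{and}\qquad\int\E_k=\int\nu_k\le cr^2\quad\text{for every }k.
\end{equation}

It follows that $(x_k)$ converges in norm almost everywhere to a function $x_\infty$ with values in $B_X$, and $\|x_\infty-x_0\|\le\rho$. Also $\int(s_k-\|g_k\|)\le c2^{-k}r^2$, so $s_k\to\|g_\infty\|$ almost everywhere.

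By the symmetry of $P_k$ we have $\int\E_k=2^k\int(\sigma_k-\langle a_k,x_k\rangle)$. So \eqref{eq-pos} and \eqref{eq-mass} give
$$
\int\bigl(\|\phi_{k-1}\|-\langle\phi_{k-1},x_k\rangle\bigr)\le c2^{-k}r^2.
$$
Letting $k\to\infty$, we conclude that $\langle g_\infty,x_\infty\rangle=\|g_\infty\|$ almost everywhere.

\medskip
\emph{Step 3. Choice of a point of the torus.} Let $k<N$. The second identity in Lemma \ref{le-P}(ii) gives
\begin{align*}
2^k(s_k-s_N)&=P_k\bigl(2^k\sigma_k-2^N\sigma_N+(2^N-2^k)s_N\bigr)\\
&=P_k\bigl(\E_k-\E_N+\nu_N-2^k(s_N-\langle g_k,b_k\rangle)\bigr).
\end{align*}
By \eqref{eq-conv} we have $s_N\ge\|g_N\|\ge\langle g_k,b_k\rangle-2^{-k}\beta$. By \eqref{eq-energy} we have $\E_m-\E_{m+1}\le3\beta\|w_m\|-R_m$ for every $m$. Using \eqref{eq-R} we deduce that
\begin{equation}\label{eq-gap}
2^k(s_k-s_N)\le P_k(\nu_N+3\beta\rho)+c\beta\qquad(k<N).
\end{equation}

In view of \eqref{eq-mass} and Lemma \ref{le-P}(v), there is a constant $c_1$, depending only on $d$, such that each of the sets
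$$
\Omega_N=\Bigl\{\beta\rho\le c_1r^2\ \text{ and }\ \sup_kP_k(\nu_N+3\beta\rho)\le c_1r^2\Bigr\}
$$
has measure at least $1-3^{-d}/2$. The same bound holds for the set of points that belong to infinitely many $\Omega_N$. The cube $[-\pi/3,\pi/3]^d$ has measure $3^{-d}$. So we can fix a point $\xi$ of this cube that belongs to infinitely many $\Omega_N$, and at which the almost everywhere conclusions of Step 2 hold.

We put
$$
x=x_\infty(\xi),\qquad g=g_\infty(\xi),\qquad\Gamma=\nabla g_\infty(\xi).
$$
Then (a) holds, and $\|g-f\|\le r\sqrt d+\beta$. Letting $N\to\infty$ in \eqref{eq-gap} along the indices with $\xi\in\Omega_N$, and recalling that $r^2\le\beta$, we get
\begin{equation}\label{eq-point}
s_k(\xi)\le\|g\|+c2^{-k}\beta\qquad\text{for every }k\ge0.
\end{equation}

\medskip
\emph{Step 4. The quadratic estimate.} For $z\in B_X$ write $D(z)=g(x-z)=\|g\|-g(z)$. Fix $k$ and consider
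$$
u_z=s_k-\langle g_k,z\rangle=P_k\bigl(\sigma_k-\langle a_k,z\rangle\bigr).
$$
By \eqref{eq-conv} and \eqref{eq-point}, $u_z(\xi)\le D(z)+c2^{-k}\beta$. By \eqref{eq-pos}, Lemma \ref{le-P}(iv) applies to both $u_z$ and $u_x$. Since $u_x-u_z=\langle g_k,z-x\rangle$ and $D(x)=0$, it gives
\begin{equation}\label{eq-grad}
\bigl|\nabla Q_kg_k(\xi)(z-x)\bigr|\le c\bigl(2^{k/2}D(z)+2^{-k/2}\beta\bigr).
\end{equation}

Now we compare $\nabla Q_kg_k(\xi)$ with $\Gamma$. By \eqref{eq-incr} and Lemma \ref{le-P}(i),
$$
\|\nabla(Q_k-I)(g_k-g_0)\|_\infty\le c\beta\sum_{m<k}2^{m/2-k}\le c2^{-k/2}\beta.
$$
Moreover $\nabla Q_kg_0=e^{-2^{-k}}\nabla g_0$. Together with \eqref{eq-conv}, these relations yield
$$
\bigl\|\nabla Q_kg_k(\xi)-e^{-2^{-k}}\Gamma\bigr\|\le c2^{-k/2}\beta.
$$
So \eqref{eq-grad} implies that
$$
|\Gamma(z-x)|\le c\bigl(2^{k/2}D(z)+2^{-k/2}\beta\bigr)\qquad\text{for every }k\ge0.
$$
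If $0<D(z)\le\beta$, we choose $k$ with $2^k\le\beta/D(z)<2^{k+1}$. If $D(z)=0$, we let $k\to\infty$. In both cases
\begin{equation}\label{eq-quad}
|\Gamma(z-x)|^2\le c\beta D(z).
\end{equation}

It remains to check \eqref{eq-quad} when $D(z)>\beta$. We know that $\|g-g_0(\xi)\|\le\beta$ and $|Gx_0|^2\le2r^2$. Hence $\|g\|\ge g(x_0)\ge1-c\beta$. Since $f(z)\le1-\frac12|Gz|^2$, we obtain
$$
D(z)\ge\tfrac12|Gz|^2-r\sqrt d\,|Gz|-c\beta\qquad(z\in B_X).
$$
Therefore $|Gz|^2\le c(D(z)+\beta)$, and in particular $|Gx|^2\le c\beta$. By \eqref{eq-conv}, the coordinates of $\Gamma$ satisfy $\|\Gamma_i-r\cos\xi_i\,G_i\|\le c\beta$. So, if $D(z)>\beta$, then
$$
|\Gamma(z-x)|\le r|G(z-x)|+c\beta\le c\sqrt{\beta D(z)}.
$$

Thus \eqref{eq-quad} holds on $B_X$. Since $\cos\xi_i\ge1/2$, the operator $G'$ with coordinates $\Gamma_i/(r\cos\xi_i)$ satisfies (b) and (c).
\end{proof}

We can now prove the first main result. For a unit vector $e\in\ell_2^n$ and $\theta>0$, let $A_{e,\theta}$ be the linear map that fixes $e$ and multiplies $e^\perp$ by $\theta$.

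\begin{theorem}\label{th-BPB}
For every $n\ge2$ there is a constant $C_n\ge1$ with the following property. Let $0<\varepsilon,\gamma<1$ and $0<\theta\le\sqrt\varepsilon/C_n$. Let $X$ be any real Banach space, and assume that $T\in B_{\LL(X,\ell_2^n)}$, $x_0\in S_X$ and $e\in S_{\ell_2^n}$ satisfy
$$
\langle Tx_0,e\rangle>1-\Bigl(\frac{\varepsilon\gamma}{C_n}\Bigr)^2.
$$
Then there are $S\in S_{\LL(X,\ell_2^n)}$ and $x\in S_X$ such that
$$
Sx=e,\qquad\|x-x_0\|<\varepsilon\qquad\text{and}\qquad\|S-A_{e,\theta}T\|<\gamma.
$$
\end{theorem}

\begin{proof}
Let $d=n-1$ and write $Tz=f(z)e+Gz$, where $G$ takes values in $e^\perp\equiv\ell_2^d$. We apply Proposition \ref{pr-main} with $r=\varepsilon\gamma/C_n$ and $\beta=Lr^2/\varepsilon$. Here $L\ge1$ depends only on $d$ and is so large that (a) gives $\|x-x_0\|<\varepsilon$.

The numbers $r$, $\beta$, $\sqrt\beta$ and $\beta/r$ are all at most $c\gamma/C_n$. So, if $C_n$ is large, then $1/2\le\|g\|\le2$ and $x\in S_X$. We define
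$$
f'=\frac g{\|g\|}\qquad\text{and}\qquad G''z=G'z-f'(z)G'x.
$$
By (b), $\|f'-f\|$, $|G'x|$ and $\|G''-G\|$ are at most $c\gamma/C_n$.

Since $G''z=G'(z-x)+(1-f'(z))G'x$, condition (c) gives $|G''z|^2\le c\varepsilon^{-1}(1-f'(z))$ on $B_X$. Applying this to $z$ and to $-z$, we get
$$
|G''z|^2\le c\varepsilon^{-1}\bigl(1-|f'(z)|\bigr)\le c\varepsilon^{-1}\bigl(1-f'(z)^2\bigr)\qquad(z\in B_X).
$$
Let $Sz=f'(z)e+\theta G''z$. Then $Sx=e$. If $C_n$ is large enough, we also have $\|S\|\le1$ and $\|S-A_{e,\theta}T\|<\gamma$.
\end{proof}

We will use the theorem with $\varepsilon=1/2$ and $\theta_n=1/(2C_n)$, letting $\gamma\to0$. This gives the following statement.
\begin{equation}\label{eq-star}
\parbox{0.84\textwidth}{\emph{If $T\in\LL(X,\ell_2^n)$, $|e|=1$ and $\|T\|=\|T^*e\|=1$, then $A_{e,\theta_n}T$ is a limit of operators $S$ with $\|S\|=1$ and $e\in S(B_X)$.}}
\end{equation}

\begin{corollary}\label{cor-rank}
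Let $X$ be a real Banach space and let $Y$ be a real normed space of dimension $n\ge2$. For every $T\in\LL(X,Y)$ there is an automorphism $A$ of $Y$ such that
$$
\|A\|\,\|A^{-1}\|\le2nC_n\qquad\text{and}\qquad AT\in\overline{\NA(X,Y)}.
$$
In particular, if $\dim X\ge n$, then there is a norm attaining operator from $X$ onto $Y$.
\end{corollary}

\begin{proof}
By John's theorem we may assume that $Y=\R^n$, that $\|\cdot\|\le|\cdot|\le\sqrt n\,\|\cdot\|$, and that $\|y_0\|=|y_0|=1$ for some $y_0$. We may also assume that $T$ has norm one as an operator into $\ell_2^n$.

Choose a Euclidean unit vector $e$ with $\|T^*e\|=1$, and an orthogonal map $O$ with $Oe=y_0$. If $S$ is as in \eqref{eq-star}, then $OS$ has norm one as an operator into $Y$ and attains it. So $A=OA_{e,\theta_n}$ works. The last assertion follows because the surjections onto $Y$ form an open set.
\end{proof}

Thus, between any two infinite-dimensional real Banach spaces there are norm attaining operators of every finite rank. Infinite rank cannot be reached in general, since every norm attaining operator from $c_0$ into a strictly convex space has finite rank (see \cite{Ma}).

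We turn to property B. At a flat point the factor $\theta_n$ is harmless, provided that the image of $B_X$ touches the sphere there and is bounded by a paraboloid. The next lemma shows that a small perturbation produces this situation.

\begin{lemma}\label{le-slide}
Let $Y=(\R^n,\|\cdot\|)$, $n\ge2$, and assume that almost every point of $S_Y$ is flat. Let $T\in S_{\LL(X,Y)}$ and $0<\varepsilon<1/4$. Then there are a flat point $y$ with supporting functional $y^*$, a functional $f\in S_{X^*}$, an operator $G:X\to\ker y^*$ and $M>0$ such that the operator $T_1z=f(z)y+Gz$ satisfies
$$
\|T_1\|\le1,\qquad\|T_1-T\|\le4\varepsilon,\qquad|Gz|^2\le M\bigl(1-|f(z)|\bigr)\quad(z\in B_X).
$$
\end{lemma}

\begin{proof}
Write $B=B_Y$. By Proposition \ref{pr-convex}(a) and homogeneity, the support function of $\overline{T(B_X)}$ has a second order expansion at every unit vector outside a Borel set $Z$ of spherical measure zero. By Fubini's theorem, $\mu_B(OZ)=0$ for almost every rotation $O$. We choose such a rotation so close to the identity that
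$$
T_0=(1-\varepsilon)\frac{OT}{\|OT\|}
$$
satisfies $\|T_0-T\|\le2\varepsilon$. Let
$$
K=\overline{T_0(B_X)},\qquad V=\{v\in2\varepsilon B:K+v\subset B\},\qquad E=\{\nu:|\nu|=1,\ h_V(\nu)+h_K(\nu)=h_B(\nu)\}.
$$

The set $V$ is a convex body containing $\varepsilon B$. Since $K$ contains a vector of norm $1-\varepsilon$, the boundary of $V$ contains a vector of norm $\varepsilon$. So $\{v\in\partial V:\|v\|<2\varepsilon\}$ has positive area. For each $v$ in this set, $K+v$ touches $S_Y$. An outer unit normal of $B$ at a point of contact is an outer normal of $V$ at $v$, and it belongs to $E$. Hence $\mu_V(E)>0$, and $\mu_{V+K}(E)>0$ by Proposition \ref{pr-convex}(b).

A boundary point of $V+K$ with a normal in $E$ lies in $S_Y$, and that normal is also a normal of $B$ there. These points form a set of positive area. So one of them, say $y$, is flat and has a normal $\nu\in E\setminus OZ$. Its supporting functional $y^*$ is a positive multiple of $\nu$. Write $y=v+p$ with $v\in V$ and $p\in K$. Then $\langle\nu,p\rangle=h_K(\nu)$, so $p=\nabla h_K(\nu)$.

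The function $h_K$ is Lipschitz and has a second order expansion at $\nu$. So there is $M_0>0$ such that
$$
h_K(\nu+\ell)\le\langle\nu+\ell,p\rangle+M_0|\ell|^2\qquad(\ell\in\R^n).
$$
For $p'\in K$ we take $\ell=(p'-p)/(2M_0)$ and obtain
\begin{equation}\label{eq-parab}
|p'-p|^2\le4M_0\langle\nu,p-p'\rangle.
\end{equation}

We have $\|T_0^*y^*\|=y^*(p)\ge1-2\varepsilon$. Define
$$
f=\frac{T_0^*y^*}{y^*(p)}\qquad\text{and}\qquad Gz=T_0z-f(z)p.
$$
Then $\|f\|=1$, $G$ takes values in $\ker y^*$, and $T_1z=T_0z+f(z)v$. In particular $\|T_1-T\|\le4\varepsilon$.

Let $z\in B_X$ with $t=f(z)\ge0$. Then
$$
T_1z=t(T_0z+v)+(1-t)T_0z\in B.
$$
Moreover $Gz=(T_0z-p)+(1-t)p$ and $y^*(p-T_0z)\le1-t$. So \eqref{eq-parab} gives $|Gz|^2\le M(1-t)$, with $M$ independent of $z$. The case $f(z)<0$ follows by symmetry.
\end{proof}

\begin{theorem}\label{th-B}
Let $Y$ be a finite-dimensional real normed space such that almost every point of $S_Y$ is flat. Then $Y$ has property B.
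\end{theorem}

\begin{proof}
By the Bishop-Phelps Theorem we may assume that $n=\dim Y\ge2$. Let $X$ be a Banach space, $T\in S_{\LL(X,Y)}$ and $0<\varepsilon<1/4$. Take $y,y^*,f,G,M$ and $T_1$ as in Lemma \ref{le-slide}, and put $M_1=2M/\theta_n^2$.

Since $y$ is flat, there is $0<\delta<1/2$ such that
\begin{equation}\label{eq-flat}
1-\delta\le t\le1,\quad u\in\ker y^*,\quad|u|^2\le M_1(1-t)\quad\Longrightarrow\quad\|ty+u\|\le1.
\end{equation}
Indeed, $\|ty+u\|=t+o(|u|^2)$ uniformly for $1/2\le t\le1$.

The operator $z\mapsto(f(z),M^{-1/2}Gz)$ has norm one as a map into the Euclidean space $\R\oplus_2(\ker y^*,|\cdot|)$. We apply \eqref{eq-star} to it with $e=(1,0)$, and rescale the second component. We obtain $x\in S_X$, $f'\in S_{X^*}$ and $G':X\to\ker y^*$ such that $f'(x)=1$,
\begin{equation}\label{eq-final}
|G'z|^2\le\frac M{\theta_n^2}\bigl(1-f'(z)^2\bigr)\le M_1\bigl(1-|f'(z)|\bigr)\qquad(z\in B_X),
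\end{equation}
and $\|f'-f\|+\|G'-G\|<\varepsilon\delta/2$. Here $G$ and $G'$ are normed as operators into $Y$.

Define $Sz=f'(z)y+(1-\varepsilon)G'z$. By \eqref{eq-final}, $G'x=0$, so $Sx=y$. Let $z\in B_X$. If $|f'(z)|\ge1-\delta$, then $\|Sz\|\le1$ by \eqref{eq-flat} and \eqref{eq-final}. Otherwise $|f(z)|\le1-\delta/2$, and
$$
\|Sz\|\le\|(1-\varepsilon)T_1z+\varepsilon f(z)y\|+\frac{\varepsilon\delta}2\le1-\varepsilon+\varepsilon\Bigl(1-\frac\delta2\Bigr)+\frac{\varepsilon\delta}2=1.
$$
Hence $S$ attains its norm at $x$. Finally $\|G\|\le2$, so $\|S-T_1\|\le3\varepsilon$ and $\|S-T\|\le7\varepsilon$.
\end{proof}

We give the set of norms on $\R^n$ the topology of uniform convergence on bounded sets. It is a Baire space, being an open subset of the complete metric space of seminorms.

\begin{corollary}\label{cor-generic}
For every $n$, the norms on $\R^n$ with property B form a residual set. In particular, in every finite dimension there are smooth and strictly convex spaces with property B.
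\end{corollary}

\begin{proof}
Let $U$ be the open Euclidean unit ball. For $k\ge1$, let $\mathcal U_k$ be the set of norms $N$ for which there is $\varphi\in C_c^\infty(U)$ with $0\le\varphi\le1$ and
$$
\int_UN\,\Delta\varphi+\int_U(1-\varphi)<\frac1k.
$$
This set is open. It contains every polyhedral norm $N$, because in that case the measure $\Delta N$ is carried by finitely many hyperplanes. So $\mathcal U_k$ is dense.

Let $N\in\bigcap_k\mathcal U_k$, and let $\psi$ be the density of the absolutely continuous part of $\Delta N$. The left-hand side above is at least $\int_U\min\{1,\psi\}$. Hence $\psi=0$ almost everywhere in $U$. By Proposition \ref{pr-convex}(a), the Hessian of $N$, which is positive semidefinite, vanishes almost everywhere in $U$. By homogeneity, almost every point of the unit sphere of $N$ is flat, and Theorem \ref{th-B} applies.

The last assertion follows because the smooth and strictly convex norms also form a residual set \cite{Kl}.
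\end{proof}

Let us point out that the factor $\theta$ has not been removed from Theorem \ref{th-BPB}, and that a Euclidean sphere of positive dimension has no flat points. So the results above do not decide whether $\ell_2^n$ itself has property B.

\end{document}
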